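\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mul}{\mathcal{M}_{ul}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lim}{Lim}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Euler solutions without finite energy or decay]
{Weak Solutions to the 2D Euler Equations without Finite Energy or Decay}
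\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove global existence of weak solutions to the two-dimensional Euler equations for every initial velocity in $L^1_{ul}(\R^2)$ whose vorticity is bounded below, up to an integrable function. The vorticity may be a measure with atoms, and it need not decay at infinity. This removes both the energy and the decay hypotheses from Delort's theorem. It also removes the defect measure from Poupaud's theorem on nonnegative measures. A spectral Serfati identity gives bounds that are uniform in the viscosity and do not involve the energy. A localized moment of inertia then allows us to pass to the limit in the nonlinear term in the presence of atoms.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\noindent In \cite{AACK}, Ambrose, Aschoff, Cozzi, and Kelliher constructed global weak solutions of the inviscid SQG equations for data that do not decay at infinity. Their method cuts the velocity at a frequency. The part below the cut is controlled by a Serfati identity, that is, by the equation itself integrated in time. Above the cut, the oddness of the kernel produces a cancellation in the nonlinear term. We apply this idea to the planar vorticity equation,
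\begin{align}\label{e:E}\tag{$E_\nu$}
\begin{cases}
\partial_t\omega+\dv(u\omega)=\nu\Delta\omega &\text{in }[0,T]\times\R^2,\\
\curl u=\omega,\quad \dv u=0 &\text{in }[0,T]\times\R^2,\\
u|_{t=0}=u_0 &\text{in }\R^2.
\end{cases}
\end{align}
The case $\nu=0$ is the Euler equations. When the vorticity $\omega$ is a finite measure, one takes $u=K*\omega$ with $K(x)=x^\perp/(2\pi|x|^2)$. Without decay this integral may diverge, so we regard the velocity $u$ as the unknown.

Delort \cite{Delort} proved that $(E_0)$ has a global weak solution if $\omega_0=\curl u_0$ is a nonnegative measure with compact support and $u_0$ has locally finite energy. The energy is what keeps the vorticity from concentrating into atoms. For an arbitrary nonnegative finite measure, the available existence theorem is that of Poupaud \cite{Poupaud}. There the equation acquires an additional unknown, a \emph{defect measure} carried by the atoms. To our knowledge, it has remained open whether the equation can be solved without this term.

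We show that it can, and that decay at infinity is not needed either. Below, $S_R$ denotes radial mollification at scale $R$, and $L^1_{ul}$ and $\Mul$ are the spaces of uniformly locally integrable functions and uniformly locally finite measures (see Section~\ref{S:Prelim}). Our main result, proved in Section~\ref{S:Existence}, is the following.

\begin{theorem}\label{T:Main}
Let $u_0\in L^1_{ul}(\R^2)$ be divergence-free, and assume that
\[
\omega_0=\curl u_0\ge -b-g_0
\]
for some constant $b\ge0$ and some nonnegative $g_0\in L^1(\R^2)$. Then $(E_0)$ has a weak solution on $[0,\infty)$ with initial velocity $u_0$, which is a vanishing viscosity limit. For all $t\ge0$ it satisfies $\omega(t)\ge-b-g(t)$ with $\norm{g(t)}_{L^1}\le\norm{g_0}_{L^1}$, and
\begin{align}
\norm{u(t)}_{L^1_{ul}}+\norm{\omega(t)}_{\Mul}&\le Ce^{Ct},\label{e:MainBound}\\
\norm{S_R(u(t)-u_0)}_{L^\infty}&\le Ce^{Ct}R^{-1}\quad\text{for all }R\ge1.\label{e:FarField}
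\end{align}
The constant $C$ depends only on $b$, $\norm{g_0}_{L^1}$, and $\norm{u_0}_{L^1_{ul}}$.
\end{theorem}

\begin{remark}
The admissible data form a convex cone. It contains $K*\omega_0$ for every finite measure $\omega_0$ whose singular part is nonnegative, and every bounded divergence-free field with bounded vorticity. For any nonnegative $\mu\in\Mul$, it also contains a field with vorticity $\mu-S_1\mu$, namely $K_1*\mu$ in the notation of \eqref{e:KR}. So the singular part of $\omega_0$ may combine infinitely many point vortices, unbounded vortex sheets, and fractal measures, with no periodicity. Estimate \eqref{e:FarField} excludes the solutions that arise from a given one by passing to an accelerated frame.
\end{remark}

We use the following notion of solution.

\begin{definition}\label{D:Weak}
Let $\nu\ge0$. A weak solution to \eqref{e:E} on $[0,T]$ is a divergence-free $u\in C([0,T];L^1_{loc}(\R^2))$ such that $u(t)$ is bounded in $L^1_{ul}$, $\omega(t)=\curl u(t)$ is bounded in $\Mul$, and
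\begin{equation}\label{e:Weak}
\pair{\omega(t)}{\phi}-\pair{\omega(0)}{\phi}
=\int_0^t\big(Q(u(s),\phi)+\nu\pair{\omega(s)}{\Delta\phi}\big)\,ds
\end{equation}
for all $\phi\in C_c^\infty(\R^2)$ and $t\in[0,T]$. Here $\pair{\omega}{\phi}=\int\phi\,d\omega$ and
\begin{equation}\label{e:Q}
Q(u,\phi):=\lim_{\eps\to0}\int_{\R^2}S_\eps u\cdot\nabla\phi\,d\omega .
\end{equation}
\end{definition}

\begin{remark}
The limit in \eqref{e:Q} always exists, by Lemma~\ref{L:Q}. For finite measures, \eqref{e:Weak} is the symmetrized vorticity formulation with the diagonal removed, as in \cite{Schochet96,Poupaud}, with no defect term. If $u\in L^2_{loc}$ it is the usual weak formulation. For finitely many distinct point vortices it is the Helmholtz--Kirchhoff system.
\end{remark}

The main step in the proof is a weak stability theorem that allows the limit to have atoms.

\begin{theorem}\label{T:Stability}
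Let $u^n$ be weak solutions to $(E_{\nu_n})$ on $[0,T]$, where $0\le\nu_n\le1$ and $\nu_n\to0$. Assume that there are a constant $M$ and a function $\varrho$ with $\varrho(r)\to0$ as $r\to0$ such that, for all $n$, $t$, $x$, and $r$,
\begin{align}
\norm{u^n(t)}_{L^1_{ul}}+\norm{\omega^n(t)}_{\Mul}&\le M,\label{e:H1}\\
\omega^n(t)^-(B_r(x))&\le\varrho(r).\label{e:H2}
\end{align}
If $u^n\to u$ in $C([0,T];L^1_{loc})$, then $u$ is a weak solution to $(E_0)$. Moreover, $t\mapsto\pair{\omega(t)}{\phi}$ is differentiable at every $t$, with derivative $Q(u(t),\phi)$.
\end{theorem}

Hypothesis \eqref{e:H2} concerns only the negative part $\omega^-$, and holds trivially for nonnegative vorticity. For finite measures we obtain the following.

\begin{cor}\label{C:Finite}
In each statement below, the velocity is $u=K*\omega$, and convergence is against $C_c(\R^2)$ at every time.
\begin{enumerate}[label=\textup{(\alph*)}]
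\item Let $\omega_0$ be a nonnegative finite measure and let $\nu_n\to0$. A subsequence of the Navier--Stokes solutions with viscosity $\nu_n$ and initial vorticity $\omega_0$ converges to a global weak solution of $(E_0)$.
\item The same holds for any sequence of point vortex systems with positive circulations, bounded total circulation, and initial vorticities converging to $\omega_0$.
\item Let $\omega_0=\sum_{i=1}^Nm_i\delta_{z_i}+f_0$, with $m_i>0$ and $f_0\in L^1\cap L^p$ of any sign, $1\le p<\infty$. Then $(E_0)$ has a global weak solution of the form $\sum_im_i\delta_{z_i(t)}+f(t)$, with $z_i\in C^{1/2}_{loc}([0,\infty))$ and $f\in L^\infty(0,\infty;L^1\cap L^p)$.
\end{enumerate}
\end{cor}

\smallskip\noindent\textbf{The approach.}
Theorem~\ref{T:Main} is proved in three phases.
\begin{enumerate}[label=\Roman*.]
\item Bound smooth viscous solutions by means of a Serfati identity, without using the energy.
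\item Extract a limit as $\nu\to0$.
\item Show that the limit solves the equation, whether or not it has atoms.
\end{enumerate}

\smallskip\noindent\textbf{Phase I.}
As in \cite{AACK}, we write the low frequencies of the velocity as the time integral of an integrable kernel acting on the flux. Here the flux is $u\otimes u$, for which we have no local bound. The kernel, however, sees only the traceless part of $u\otimes u$, and symmetrization bounds the high-frequency portion of that part by the square of the local mass of $\omega$. The lower bound on $\omega$ then controls the local mass by the low frequencies. The resulting inequality is quadratic, and we close it by enlarging the scale of the cut geometrically in time. Choosing the cut according to the size of the solution is familiar from the case of bounded vorticity \cite{Serfati,ST}.

\smallskip\noindent\textbf{Phase II.}
Our approximations come from the following theorem. We write $\mathbb{P}$ for the Leray projection.

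\begin{theorem}[\cite{GMS}]\label{T:GMS}
Let $\nu>0$, and let $u_0\in L^\infty(\R^2)$ be divergence-free. There is a unique $u$, bounded on $[0,T]\times\R^2$ for every $T$, such that
\begin{equation}\label{e:Mild}
u(t)=e^{\nu t\Delta}u_0-\int_0^te^{\nu(t-s)\Delta}\,\mathbb{P}\dv(u\otimes u)(s)\,ds .
\end{equation}
It is a smooth solution of the Navier--Stokes equations for $t>0$.
\end{theorem}

If $u_0\in C_b^\infty$, meaning that all its derivatives are bounded, then differentiating \eqref{e:Mild} shows that $u\in C^1([0,T];C^k_b)$ for all $k$ and $T$.

\smallskip\noindent\textbf{Phase III.}
In \cite{AACK} the high-frequency part of the nonlinear term is uniformly small because the scalar is bounded. In \cite{Delort} it is small because there are no atoms. In our setting it is not small, and it is replaced by a time average.

Over a time interval of length $r^2$, almost all the mass near an atom stays within distance $r$ of it, because the interactions inside a cluster do not change its moment of inertia. Near each large atom we may therefore replace the test function by its linearization, at a cost $o(r^2)$. For an affine test function the symmetrized kernel vanishes.

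Modifying the test function near a concentration set goes back to DiPerna and Majda \cite{DM}. Schochet \cite{Schochet95} proved cancellation for sequences of bounded energy that are assumed to concentrate along a $C^{1/2}$ curve. The use of the moment of inertia to confine a vortex is due to Marchioro and Pulvirenti \cite{MP93}. What is new here is an argument at a single time that needs no information on where, or how, the concentration takes place.

\smallskip\noindent\textbf{A brief history of measure-valued vorticity.}
Delort's theorem was extended to integrable vorticity by Vecchi and Wu \cite{VW}, and its proof was simplified by Schochet \cite{Schochet95}. Convergence of viscous and vortex approximations was proved in \cite{Majda,LX,Schochet96}. All of these works assume an energy bound. Recent preprints \cite{Li,VS} announce existence for vortex sheet data with no sign condition. Such data have locally finite energy, which excludes atoms.

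For infinite energy, existence without a defect is known for particular classes of measures. Bohun, Bouchut, and Crippa \cite{BBC} treat $\omega_0\in L^1$. Point vortices in a background vorticity were treated by Marchioro and Pulvirenti \cite{MP91} for a bounded background, and by Lopes Filho, Miot, and Nussenzveig Lopes \cite{LMN} for a background in $L^p$, $p>2$. The Navier--Stokes equations are well-posed for every finite measure \cite{GMO,GG}, and Gallay \cite{Gallay} identified their inviscid limit for finitely many point vortices.

The global theory without decay began with Serfati \cite{Serfati}, for bounded velocity and vorticity; see also \cite{AKLN}. It has been extended to mildly unbounded vorticity \cite{Taniuchi} and to growing velocity \cite{CK}. We know of no earlier global result for measures that are neither periodic nor decaying.

\smallskip\noindent\textbf{Organization of the paper.}
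Section~\ref{S:Prelim} introduces the frequency splitting and estimates the nonlinear term. Phases I, II, and III occupy Sections~\ref{S:Apriori}, \ref{S:Candidate}, and \ref{S:Existence}. The results stated above are proved at the end of Section~\ref{S:Existence}.

\section{Definitions and preliminary lemmas}\label{S:Prelim}

Balls are open, $B_r=B_r(0)$, and $\nabla^\perp=(-\partial_2,\partial_1)$. We set
\[
\norm{u}_{L^1_{ul}}=\sup_x\int_{B_1(x)}|u|,\qquad
\norm{\omega}_{\Mul}=\sup_x|\omega|(B_1(x)).
\]
Since $\pair{\omega}{\phi}=-\int u\cdot\nabla^\perp\phi$, the map $u\mapsto\pair{\omega}{\phi}$ is continuous on $L^1_{loc}$. Fix $\theta\in C_c^\infty(B_2)$ with $0\le\theta\le1$ and $\theta=1$ on $B_1$, and write $\theta_{z,r}(x)=\theta((x-z)/r)$.

\subsection{The low-pass operators}
Fix a radial, nonnegative $\chi\in C_c^\infty(B_1)$ with integral one. For $R>0$, let $\chi_R=R^{-2}\chi(\cdot/R)$ and $S_Ru=\chi_R*u$. This operator plays the role of the Littlewood--Paley cutoff of \cite{AACK} at frequency $1/R$. Set
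\begin{equation}\label{e:KR}
k_R=\chi_R*K,\qquad K_R=K-k_R .
\end{equation}
By Newton's theorem, $k_R(x)=K(x)\int_{|y|\le|x|}\chi_R(y)\,dy$. Hence $K_R$ is odd, is supported in $B_R$, and is a multiple of $K$ by a radial function with values in $[0,1]$. Also $k_R$ is smooth, and
\begin{equation}\label{e:KernelBounds}
\norm{K_R}_{L^1}\le R,\qquad |\nabla^2k_R(x)|\le C(R+|x|)^{-3}.
\end{equation}

For a divergence-free $u\in L^1_{ul}$ with $\omega\in\Mul$, define
\[
U_R=\norm{S_Ru}_{L^\infty},\qquad M_R=\sup_x|\omega|(B_R(x)),\qquad A_R=U_R+\frac{M_R}{R}.
\]

\begin{lemma}\label{L:Split}
For every $R>0$,
\begin{equation}\label{e:Split}
u=S_Ru+K_R*\omega .
\end{equation}
There is an absolute constant $C$ such that, for $R'\ge R$,
\begin{equation}\label{e:Upscale}
U_{R'}+\frac1{R'^2}\sup_x\int_{B_{R'}(x)}|u|\le CA_R .
\end{equation}
If $\omega\ge-b-g$ with $b,g\ge0$, then
\begin{equation}\label{e:Mass}
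M_R\le C\big(RU_R+bR^2+\norm{g}_{L^1}\big).
\end{equation}
\end{lemma}

\begin{proof}
We have $K_R=\nabla^\perp G_R$, where $G_R$ has compact support and $\Delta G_R=\delta_0-\chi_R$. Since $\nabla^\perp\omega=\Delta u$, it follows that $K_R*\omega=G_R*\Delta u=u-S_Ru$.

By \eqref{e:KernelBounds} and a covering argument,
\[
\int_{B_{R'}(x)}|K_R*\omega|\le R\,|\omega|(B_{2R'}(x))\le CR'^2M_R/R .
\]
With \eqref{e:Split} this bounds the average of $|u|$ on $B_{R'}(x)$, and that average bounds $|S_{R'}u(x)|$. This gives \eqref{e:Upscale}.

For \eqref{e:Mass}, let $\psi=\chi_R*\theta_{x,2R}$. This function takes values in $[0,1]$, equals $1$ on $B_R(x)$, and is supported in $B_{5R}(x)$. We have
\[
\pair{\omega}{\psi}=-\int S_Ru\cdot\nabla^\perp\theta_{x,2R}\le CRU_R .
\]
Integrating $\psi$ against the inequality $|\omega|\le\omega+2b+2g$ gives the result.
\end{proof}

\subsection{The nonlinear term}
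For $x\ne y$, let
\[
H^R_\phi(x,y)=\tfrac12K_R(x-y)\cdot\big(\nabla\phi(x)-\nabla\phi(y)\big),
\]
and set $H^R_\phi(x,x)=0$. We write $H_\phi$ for the same kernel with $K$ in place of $K_R$. These are the kernels of \cite{Delort,Schochet95}. Both are bounded by the supremum of $|\nabla^2\phi|$ on the segment $[x,y]$, and $H^R_\phi$ vanishes unless $0<|x-y|<R$.

\begin{lemma}\label{L:Q}
The limit in \eqref{e:Q} exists, and for every $R>0$,
\begin{equation}\label{e:QSplit}
Q(u,\phi)=\int S_Ru\cdot\nabla\phi\,d\omega+\iint H^R_\phi(x,y)\,d\omega(x)\,d\omega(y).
\end{equation}
If $\norm{u}_{L^1_{ul}}+\norm{\omega}_{\Mul}\le M$ and $\phi$ is supported in a ball of radius $L$, then
\begin{equation}\label{e:QBound}
|Q(u,\phi)|\le C(M,L)\big(\norm{\nabla\phi}_{L^\infty}+\norm{\nabla^2\phi}_{L^\infty}\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{e:Split}, $S_\eps u-S_Ru=(K_R-K_\eps)*\omega$, and the kernel $K_R-K_\eps=k_\eps-k_R$ is smooth, odd, and compactly supported. Exchanging $x$ and $y$ gives
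\[
\int(S_\eps u-S_Ru)\cdot\nabla\phi\,d\omega=\iint\big(H^R_\phi-H^\eps_\phi\big)\,d\omega\,d\omega .
\]
As $\eps\to0$, $H^\eps_\phi\to0$ at every point, so dominated convergence gives \eqref{e:QSplit}. Taking $R=1$ gives \eqref{e:QBound}.
\end{proof}

For smooth $u$ we have $\curl\dv(u\otimes u)=\dv(u\omega)$, and therefore
\begin{equation}\label{e:QSmooth}
Q(u,\phi)=\int u\cdot\nabla\phi\;\omega\,dx=-\int u\otimes u:\nabla\nabla^\perp\phi\,dx .
\end{equation}
The last expression still equals $Q(u,\phi)$ when $u\in L^2_{loc}$. Indeed, $\omega$ then has no atoms, so the diagonal does not contribute and one can pass to the limit in \eqref{e:QSplit} along mollifications of $u$.

The next lemma bounds the right side of \eqref{e:QSmooth} without using the energy.

\begin{lemma}\label{L:Stress}
Let $u\in C_b^\infty$ be divergence-free and let $0<R\le R'$. Let $\phi$ be a smooth function with $|\nabla^2\phi(y)|\le(R'+|y-x_0|)^{-3}$ for some $x_0$. Then, for an absolute constant $C$,
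\[
\Big|\int u\otimes u:\nabla\nabla^\perp\phi\Big|\le\frac{C}{R'}A_R^2 .
\]
\end{lemma}

\begin{proof}
Enumerate $R\Z^2$ as $(x_j)$, and let $(\beta_j)$ be a smooth nonnegative partition of unity with $\supp\beta_j\subset B_{2R}(x_j)$. By \eqref{e:Split},
\[
u=v+\sum_jw_j,\qquad v=S_Ru,\qquad w_j=K_R*(\beta_j\omega).
\]
Each $w_j$ is smooth, divergence-free, and supported in $B_{3R}(x_j)$. Since $\curl w_j=\beta_j\omega-S_R(\beta_j\omega)$,
\[
\norm{w_j}_{L^1}\le CRM_R,\qquad\norm{\curl w_j}_{L^1}\le CM_R .
\]
Let $c_j$ be the supremum of $|\nabla^2\phi|$ on $B_{9R}(x_j)$. Because $R\le R'$,
\[
\int|\nabla^2\phi|+R^2\sum_jc_j\le\frac C{R'} .
\]
The term $v\otimes v$ therefore contributes at most $CU_R^2/R'$. The terms that involve $v$ and one $w_j$ contribute at most $CU_RRM_R\sum_jc_j\le CU_RM_R/(RR')$.

A smooth, compactly supported, divergence-free field $w$ equals $K*\curl w$. So \eqref{e:QSmooth}, symmetrization, and polarization give
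\[
\int(w_j\otimes w_l+w_l\otimes w_j):\nabla\nabla^\perp\phi
=-2\iint H_\phi(x,y)\curl w_j(x)\curl w_l(y)\,dx\,dy .
\]
The left side vanishes unless $|x_j-x_l|<6R$. In that case both fields are supported in $B_{9R}(x_j)$, and the right side is bounded by $Cc_jM_R^2$. Each $j$ has boundedly many such $l$, so these terms contribute at most $CM_R^2/(R^2R')$.
\end{proof}

\subsection{Compactness}

\begin{lemma}\label{L:Compact}
Let $u^n$ be weak solutions to $(E_{\nu_n})$ on $[0,T]$, with $\nu_n\le1$, that satisfy \eqref{e:H1}. If $(S_1u^n)$ is equicontinuous on compact subsets of $[0,T]\times\R^2$, then $(u^n)$ is precompact in $C([0,T];L^1_{loc})$.
\end{lemma}

\begin{proof}
For $\eps<1$ we have $S_\eps u^n=S_1u^n+(K_1-K_\eps)*\omega^n$, with $K_1-K_\eps\in C_c^\infty$. By \eqref{e:Weak} and \eqref{e:QBound}, the last term is bounded and Lipschitz in $(t,x)$, uniformly in $n$. So $(S_\eps u^n)$ is precompact by the Arzel\`a--Ascoli theorem. On the other hand,
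\[
\norm{u^n(t)-S_\eps u^n(t)}_{L^1_{ul}}=\norm{K_\eps*\omega^n(t)}_{L^1_{ul}}\le CM\eps .\qedhere
\]
\end{proof}

\section{A Serfati identity and a priori estimates}\label{S:Apriori}

In this section $0<\nu\le1$, and $u$ is the solution given by Theorem~\ref{T:GMS} for a divergence-free $u_0\in C_b^\infty$. We assume that $\omega_0\ge-b-g_0$, with $0\le g_0\in C_b^\infty\cap L^1$.

\begin{theorem}\label{T:Apriori}
For $R>0$, $0\le s\le t$, and $i=1,2$,
\begin{equation}\label{e:Serfati}
\begin{split}
S_R\big(u_i(t)-u_i(s)\big)(x)
&=-\int_s^t\!\!\int_{\R^2}(\nabla\nabla^\perp k_{R,i})(x-y):(u\otimes u)(\tau,y)\,dy\,d\tau\\
&\qquad+\nu\int_s^t\big((\nabla^\perp\chi_R)_i*\omega\big)(\tau,x)\,d\tau .
\end{split}
\end{equation}
Moreover, for a constant $C$ depending only on upper bounds for $b$, $\norm{g_0}_{L^1}$, and $\norm{u_0}_{L^1_{ul}}$,
\begin{align}
\norm{u(t)}_{L^1_{ul}}+\norm{\omega(t)}_{\Mul}&\le Ce^{Ct},\label{e:Apriori1}\\
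\norm{S_R(u(t)-u(s))}_{L^\infty}&\le Ce^{Ct}\,\frac{t-s}{R}\quad\text{for }R\ge1 .\label{e:Apriori2}
\end{align}
\end{theorem}

We first check that the lower bound on the vorticity persists.

\begin{lemma}\label{L:Negative}
There is $g(t)\ge0$ such that $\omega(t)\ge-b-g(t)$ and
\[
\int(g(t)-\lambda)_+\le\int(g_0-\lambda)_+\quad\text{for all }\lambda\ge0 .
\]
\end{lemma}

\begin{proof}
Let $g$ be the bounded solution of $\partial_tg+u\cdot\nabla g=\nu\Delta g$ with $g(0)=g_0$. The drift is smooth, bounded, and divergence-free, so the solution operator preserves positivity and is a contraction on $L^1$ and on $L^\infty$. The function $\omega+b+g$ is a bounded solution of the same equation with nonnegative data, so it is nonnegative. The second claim follows by writing $g_0=\min(g_0,\lambda)+(g_0-\lambda)_+$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:Apriori}}]
In the plane, $S_R\mathbb{P}=k_R*\curl$. Thus $S_R\mathbb{P}\dv$ is convolution with second derivatives of $k_R$, which are integrable by \eqref{e:KernelBounds}. Applying $S_R$ to \eqref{e:Mild} and differentiating in time gives
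\[
\partial_tS_Ru=-S_R\mathbb{P}\dv(u\otimes u)+\nu\Delta S_Ru .
\]
Since $\Delta u=\nabla^\perp\omega$, this is \eqref{e:Serfati}.

Let $1\le R\le R'$, and use \eqref{e:Serfati} at scale $R'$. We bound the first term by Lemma~\ref{L:Stress} with $\phi=k_{R',i}(x-\cdot)$. The integrand in the second term is at most $CM_{R'}/R'^3\le CA_R/R'$. Hence
\begin{equation}\label{e:LowFreq}
\norm{S_{R'}(u(t)-u(s))}_{L^\infty}\le\frac C{R'}\int_s^t\big(A_R^2+A_R\big)\,d\tau .
\end{equation}

Set $\beta=1+b+\norm{g_0}_{L^1}$. By \eqref{e:Mass} and Lemma~\ref{L:Negative}, $A_R\le C(U_R+\beta R)$ for $R\ge1$. So \eqref{e:LowFreq} with $R'=R$ gives
\begin{equation}\label{e:Riccati}
U_R(t)\le U_R(s)+\frac{C_1}{R}\int_s^t(U_R+\beta R)^2\,d\tau ,
\end{equation}
with $C_1$ absolute. Let $\tau_0=1/(10C_1\beta)$, which does not depend on $R$.

Suppose that $U_R(s)\le\beta R$. Since $U_R$ is continuous in time, \eqref{e:Riccati} implies that $U_R\le2\beta R$ on $[s,s+\tau_0]$. On that interval we then have $A_R\le C\beta R$. By \eqref{e:Upscale}, there is an absolute $C_2\ge2$ such that $U_{R'}\le C_2\beta R$ on the same interval, for all $R'\ge R$. In particular,
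\[
U_R(s)\le\beta R\quad\Longrightarrow\quad U_{C_2R}(s+\tau_0)\le\beta\,C_2R .
\]

For every $R\ge1$ we have $U_R(0)\le C\norm{u_0}_{L^1_{ul}}$, so the hypothesis holds at $s=0$ with $R_0=1+C\norm{u_0}_{L^1_{ul}}$. By induction, with $R_k=C_2^kR_0$,
\[
A_{R_k}(t)\le C\beta R_k\quad\text{for }k\tau_0\le t\le(k+1)\tau_0 .
\]
By \eqref{e:Upscale}, the left side of \eqref{e:Apriori1} is at most $CR_k^2A_{R_k}\le C\beta R_k^3$ for such $t$. This proves \eqref{e:Apriori1}. It follows that $A_1(t)\le Ce^{Ct}$, and \eqref{e:Apriori2} is then \eqref{e:LowFreq} with the pair $(1,R)$ in place of $(R,R')$.
\end{proof}

\section{Construction of a candidate solution}\label{S:Candidate}

In this section $u_0$, $b$, and $g_0$ are as in Theorem~\ref{T:Main}.

\subsection{Smoothing the initial data}
Let $u_0^n=S_{1/n}u_0$ and $g_0^n=S_{1/n}g_0$. Both belong to $C_b^\infty$, and $u_0^n\to u_0$ in $L^1_{loc}$. Moreover,
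\[
\norm{u_0^n}_{L^1_{ul}}\le\norm{u_0}_{L^1_{ul}},\qquad
\curl u_0^n\ge-b-g_0^n,\qquad
\int(g_0^n-\lambda)_+\le\int(g_0-\lambda)_+,
\]
the last by Jensen's inequality. Let $u^n$ be the solution given by Theorem~\ref{T:GMS} with $\nu=1/n$ and initial velocity $u_0^n$. By \eqref{e:QSmooth}, it is a weak solution in the sense of Definition~\ref{D:Weak}.

\subsection{Passing to the limit}

\begin{prop}\label{P:Candidate}
The sequence $(u^n)$ satisfies \eqref{e:H1} and \eqref{e:H2} on every interval $[0,T]$. A subsequence converges in $C([0,T];L^1_{loc})$, for every $T$, to a field $u$ with $u(0)=u_0$. The limit satisfies \eqref{e:MainBound}, \eqref{e:FarField}, and the lower bound on $\omega(t)$ stated in Theorem~\ref{T:Main}.
\end{prop}

\begin{proof}
Estimate \eqref{e:Apriori1} gives \eqref{e:H1}. By Lemma~\ref{L:Negative}, \eqref{e:H2} holds with
\[
\varrho(r)=\inf_{\lambda\ge0}\Big(\pi r^2(b+\lambda)+\int(g_0-\lambda)_+\Big),
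\]
which tends to $0$ with $r$.

The fields $S_1u^n$ are uniformly Lipschitz in $x$ by \eqref{e:H1}, and in $t$ by \eqref{e:Apriori2}. Lemma~\ref{L:Compact} and a diagonal argument give the convergent subsequence. Estimates \eqref{e:Apriori1} and \eqref{e:Apriori2} pass to the limit, the first by lower semicontinuity.

For fixed $t$, the functions $g^n(t)$ of Lemma~\ref{L:Negative} are uniformly integrable, with $L^1$ norm at most $\norm{g_0}_{L^1}$. Any weak limit point in $L^1_{loc}$ can be taken as $g(t)$.
\end{proof}

\section{Existence of a weak solution}\label{S:Existence}

\noindent Throughout this section, $u^n$ and $u$ are as in Theorem~\ref{T:Stability}. By lower semicontinuity, $u$ also satisfies the bound \eqref{e:H1}. We fix $t_0\in[0,T]$ and set
\[
J_r=[t_0-r^2,t_0+r^2]\cap[0,T].
\]
For a quantity $F$ that depends on $n$, $t$, and $r$, we write
\[
\Lim F=\limsup_{r\to0}\ \limsup_{n\to\infty}\ \sup_{t\in J_r}F .
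\]
Since $u^n\to u$ in $C([0,T];L^1_{loc})$, every continuous functional $\mathcal F$ on $L^1_{loc}$ satisfies
\begin{equation}\label{e:Continuous}
\Lim|\mathcal F(u^n(t))-\mathcal F(u(t_0))|=0 .
\end{equation}

\medskip
\noindent\textbf{Identification of the nonlinear term.}
We do not show that $Q(u^n(t),\phi)$ converges, and in general it does not, as the example of two equal vortices at a vanishing distance shows. We compute instead the time derivative of the limit.

\begin{prop}\label{P:Derivative}
For every $\phi\in C_c^\infty(\R^2)$,
\[
\lim_{\substack{h\to0\\ t_0+h\in[0,T]}}\frac{\pair{\omega(t_0+h)-\omega(t_0)}{\phi}}{h}=Q(u(t_0),\phi).
\]
\end{prop}

\begin{proof}
Let $\supp\phi\subset B_L$. Constants $C$ in this proof depend only on $M$ and $\phi$. Fix $\delta>0$, and let $Z$ be the finite set of points $z\in\overline{B_{L+2}}$ with $|\omega(t_0)|(\{z\})\ge\delta$. Fix $0<\rho\le1/2$. Let $r\le\rho/2$ be small enough that the balls $B_{2r}(z)$, $z\in Z$, are disjoint.

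We will use the quantities
\begin{equation}\label{e:Inertia}
I^n_z(t)=\int_{B_{2\rho}(z)}\min\Big(\frac{|x-z|^2}{r^2},1\Big)\,d|\omega^n(t)|(x)
\end{equation}
and $P^n(t)=(|\omega^n(t)|\otimes|\omega^n(t)|)(\mathcal A)$, where
\[
\mathcal A=\big\{(x,y)\in B_{L+2}\times B_{L+2}:|x-y|<\rho\big\}\setminus\bigcup_{z\in Z}B_r(z)\times B_r(z).
\]
Propositions~\ref{P:Inertia} and \ref{P:Pairs} below show that
\begin{equation}\label{e:Small}
\limsup_{\rho\to0}\Big(\sum_{z\in Z}\Lim I^n_z+\Lim P^n\Big)\le C\delta .
\end{equation}

For $z\in Z$, let $\ell_z$ be the first-order Taylor polynomial of $\phi$ at $z$, and set
\[
\phi_z=\theta_{z,r}\,(\phi-\ell_z),\qquad\tilde\phi=\phi-\sum_{z\in Z}\phi_z .
\]
The functions $\phi_z$ have disjoint supports, and
\[
|\phi_z(x)|\le C\min(|x-z|^2,r^2),\qquad|\nabla\phi_z|\le Cr,\qquad|\nabla^2\phi_z|\le C .
\]
Hence $\tilde\phi$ is supported in $B_{L+1}$, $\Vert\tilde\phi\Vert_{C^2}\le C$, and $\tilde\phi$ is affine on each $B_r(z)$. Also,
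\begin{equation}\label{e:Cost}
|\pair{\omega^n(t)}{\phi_z}|\le Cr^2I^n_z(t).
\end{equation}

Let $h=\pm r^2$ with $t_0+h\in[0,T]$. Using \eqref{e:Weak} for $\tilde\phi$ and \eqref{e:Cost} for the remainder, we find
\begin{equation}\label{e:Quotient}
\Big|\frac{\pair{\omega^n(t_0+h)-\omega^n(t_0)}{\phi}}{h}-\frac1h\int_{t_0}^{t_0+h}Q(u^n(t),\tilde\phi)\,dt\Big|
\le C\nu_n+C\sum_{z\in Z}\sup_{J_r}I^n_z .
\end{equation}

We split $Q(u^n,\tilde\phi)$ by \eqref{e:QSplit} with $R=\rho$. The kernel $H^\rho_{\tilde\phi}$ is bounded by $C$. It vanishes on each $B_r(z)\times B_r(z)$, because $\nabla\tilde\phi$ is constant on $B_r(z)$, and so it vanishes outside $\mathcal A$. Define
\[
\mathcal F_\rho(u)=\int S_\rho u\cdot\nabla\phi\,d\omega=-\int u\cdot\nabla^\perp(S_\rho u\cdot\nabla\phi)\,dx .
\]
Since $|\nabla\tilde\phi-\nabla\phi|\le Cr$ and $|S_\rho u^n|\le C\rho^{-2}$,
\begin{equation}\label{e:QTilde}
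|Q(u^n(t),\tilde\phi)-\mathcal F_\rho(u^n(t))|\le C\rho^{-2}r+CP^n(t).
\end{equation}

The functional $\mathcal F_\rho$ is continuous on $L^1_{loc}$. We combine \eqref{e:Quotient}, \eqref{e:QTilde}, and \eqref{e:Continuous}, and let $n\to\infty$ and then $r\to0$. This gives
\[
\limsup_{h\to0}\Big|\frac{\pair{\omega(t_0+h)-\omega(t_0)}{\phi}}{h}-\mathcal F_\rho(u(t_0))\Big|
\le C\Big(\sum_{z\in Z}\Lim I^n_z+\Lim P^n\Big).
\]
As $\rho\to0$, $\mathcal F_\rho(u(t_0))\to Q(u(t_0),\phi)$ by \eqref{e:Q}. In view of \eqref{e:Small}, every limit point of the difference quotient lies within $C\delta$ of $Q(u(t_0),\phi)$. Since $\delta$ is arbitrary, the proof is complete.
\end{proof}

It remains to prove \eqref{e:Small}, and we keep the notation of the last proof. The first estimate says that little mass can leave an atom in time $r^2$.

\begin{prop}\label{P:Inertia}
There is a constant $C$, depending only on $M$, such that for every $z\in\R^2$,
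\[
\Lim I^n_z\le C\Big(|\omega(t_0)|\big(B_{4\rho}(z)\setminus\{z\}\big)+\varrho(4\rho)\Big).
\]
In particular, $\Lim I^n_z\to0$ as $\rho\to0$.
\end{prop}

\begin{proof}
We may take $z=0$. Write $\sigma=2\rho$, so that $4r\le\sigma\le1$. Choose $\zeta\in C_c^\infty(B_2)$ with
\[
\zeta(x)=1-\tfrac12|x|^2\ \text{ for }|x|\le1,\qquad0\le\zeta(x)\le\tfrac12\ \text{ for }|x|\ge1 .
\]
Let $\zeta_r=\zeta(\cdot/r)$ and $\Psi=\theta_{0,\sigma}-\zeta_r$. Then $0\le\Psi\le1$, $\Psi(0)=0$, and $\supp\Psi\subset B_{2\sigma}$. On $B_\sigma$ we have $\Psi(x)\ge\frac12\min(|x|^2/r^2,1)$. Set
\[
Y(t)=\pair{\omega^n(t)}{\Psi}+2\varrho(2\sigma).
\]
Since $|\omega^n|=\omega^n+2(\omega^n)^-$, hypothesis \eqref{e:H2} gives
\begin{equation}\label{e:IY}
Y(t)\ge\int\Psi\,d|\omega^n(t)|\ge\tfrac12I^n_0(t).
\end{equation}

We estimate $Q(u^n,\Psi)$. By \eqref{e:QBound}, $|Q(u^n,\theta_{0,\sigma})|\le C\sigma^{-2}$. For $\zeta_r$ we use \eqref{e:QSplit} with $R=1$. The low-frequency term is at most $C/r$. For the double integral we distinguish three cases.
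\begin{itemize}
\item If $x,y\in B_r$, then $\nabla\zeta_r(x)-\nabla\zeta_r(y)=-(x-y)/r^2$, which is orthogonal to $K_1(x-y)$. So $H^1_{\zeta_r}(x,y)=0$.
\item If $x,y\in B_\sigma$ and at least one of them lies outside $B_r$, then $|H^1_{\zeta_r}|\le C/r^2$. This set of pairs has $|\omega^n|\otimes|\omega^n|$ measure at most $2MI^n_0$.
\item If one of the points lies outside $B_\sigma$, then $H^1_{\zeta_r}$ vanishes unless the other lies in $B_{2r}$ and both lie in $B_2$. In that case $|x-y|\ge\sigma/2$, so $|H^1_{\zeta_r}|\le C/(r\sigma)$.
\end{itemize}
Finally, $\nu_n|\pair{\omega^n}{\Delta\Psi}|\le C\nu_n/r^2$.

By \eqref{e:Weak} and \eqref{e:IY}, $Y$ is a nonnegative Lipschitz function with
\[
|Y'|\le\frac C{r^2}\Big(Y+\frac r\sigma+\nu_n\Big)\quad\text{a.e.}
\]
Gr\"onwall's inequality, applied forward and backward from $t_0$, gives
\[
\sup_{J_r}I^n_0\le C\Big(Y(t_0)+\frac r\sigma+\nu_n\Big).
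\]
As $n\to\infty$, $Y(t_0)$ tends to $\pair{\omega(t_0)}{\Psi}+2\varrho(2\sigma)$. Because $\Psi(0)=0$, we have
\[
\pair{\omega(t_0)}{\Psi}\le|\omega(t_0)|(B_{2\sigma}\setminus\{0\}).
\]
Letting $r\to0$ gives the stated bound. It tends to zero with $\rho$ because the punctured balls decrease to the empty set.
\end{proof}

The second estimate says that close pairs away from the large atoms carry little mass.

\begin{prop}\label{P:Pairs}
We have $\displaystyle\limsup_{\rho\to0}\Lim P^n\le C\delta$, where $C$ depends only on $M$ and $L$.
\end{prop}

\begin{proof}
Consider first the pairs in $\mathcal A$ with $x$ or $y$ in $B_\rho(z)$ for some $z\in Z$. Both points then lie in $B_{2\rho}(z)$, and at least one lies outside $B_r(z)$. These pairs have measure at most $2M\sum_zI^n_z(t)$.

For the remaining pairs, cover $B_{L+2}$ by finitely many balls $B_\rho(x_j)$ with centers in $B_{L+2}$. Choose smooth functions $0\le f_j\le1$ such that
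\[
f_j=1\ \text{ on }B_{2\rho}(x_j)\setminus\bigcup_{z\in Z}B_\rho(z),\qquad
\supp f_j\subset B_{3\rho}(x_j)\setminus Z .
\]
These functions do not depend on $n$ or $r$. If $(x,y)$ is one of the remaining pairs and $x\in B_\rho(x_j)$, then $f_j(y)=1$. By \eqref{e:H2}, the remaining pairs therefore have measure at most
\[
|\omega^n(t)|(B_{L+2})\,\max_j\int f_j\,d|\omega^n(t)|
\le C\max_j\big(\pair{\omega^n(t)}{f_j}+2\varrho(3\rho)\big).
\]
Applying \eqref{e:Continuous} to each $f_j$, we obtain
\[
\Lim P^n\le2M\sum_{z\in Z}\Lim I^n_z+C\big(m(\rho)+\varrho(3\rho)\big),
\]
where
\[
m(\rho)=\sup_{x\in B_{L+2}}|\omega(t_0)|\big(B_{3\rho}(x)\setminus Z\big).
\]

The sum tends to zero with $\rho$ by Proposition~\ref{P:Inertia}, since $Z$ is finite. We claim that $\lim_{\rho\to0}m(\rho)\le\delta$. Otherwise there would be $\delta'>\delta$, radii $\rho_k\to0$, and points $y_k\to y\in\overline{B_{L+2}}$ with $|\omega(t_0)|(B_{3\rho_k}(y_k)\setminus Z)\ge\delta'$. Then $|\omega(t_0)|(\{y\}\setminus Z)\ge\delta'$, contrary to the definition of $Z$.
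\end{proof}

This establishes \eqref{e:Small}, and we can now prove the results of the introduction.

\begin{proof}[\textbf{Proof of Theorem~\ref{T:Stability}}]
By \eqref{e:Weak} and \eqref{e:QBound}, the functions $t\mapsto\pair{\omega^n(t)}{\phi}$ are uniformly Lipschitz. Their limit $\pair{\omega(t)}{\phi}$ is therefore Lipschitz, and it is the integral of its derivative. Proposition~\ref{P:Derivative} identifies that derivative at every time, which gives \eqref{e:Weak} with $\nu=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary~\ref{C:Finite}}]
Suppose that $u^n=K*\omega^n$ are weak solutions with $\nu_n\to0$ and with $\omega^n(t)$ bounded in total variation. Then \eqref{e:H1} holds. We have $S_1u^n=k_1*\omega^n$, and $k_1$ is a uniform limit of functions in $C_c^\infty$. By \eqref{e:Weak} and \eqref{e:QBound}, the sequence $(S_1u^n)$ is equicontinuous, so Lemma~\ref{L:Compact} gives a convergent subsequence. Since $K$ vanishes at infinity, the limit satisfies $u=K*\omega$. By Theorem~\ref{T:Stability}, the limit is a weak solution of $(E_0)$ whenever \eqref{e:H2} holds.

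In (a), the Navier--Stokes solution exists globally, is unique, is smooth for $t>0$, and is nonnegative with constant mass \cite{GMO,GG}. In (b), point vortices of one sign never collide, and they form a weak solution because $k_\eps(0)=0$. In both cases \eqref{e:H2} holds with $\varrho=0$.

For (c), we may assume that the points $z_i$ are distinct. Approximate $f_0$ in $L^1\cap L^p$ by functions $f_0^n\in C_c^\infty(\R^2\setminus\{z_1,\dots,z_N\})$. Since the $m_i$ have one sign, the vortex-wave system has a global solution $\omega^n=\sum_im_i\delta_{z_i^n(t)}+f^n(t)$ \cite{MP91}. In this solution the vortices remain distinct and outside the support of $f^n(t)$, and $f^n(t)$ is a rearrangement of $f_0^n$. It is a weak solution in our sense, and \eqref{e:H2} follows from the uniform integrability of $(f_0^n)$.

It remains to show that the paths $z_i^n$ are uniformly $C^{1/2}$. Let $s<t$ and $r=\Lambda\sqrt{t-s}$. For $\tau\in[s,t]$, use \eqref{e:Weak} on $[s,\tau]$ with the test function $\theta_{z^n_i(\tau),r}$. If $r\le1$, then \eqref{e:QBound} gives
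\[
|\omega^n(s)|\big(B_{2r}(z_i^n(\tau))\big)\ge m_i-\varrho(2r)-C\Lambda^{-2}.
\]
The right side is at least $m_i/2$ if $\Lambda$ is a large constant and $t-s$ is small. As the total variation is bounded, the connected set $z_i^n([s,t])$ contains boundedly many points at mutual distance at least $4r$. Its diameter is therefore at most $Cr$.

Along a subsequence the paths converge locally uniformly. The functions $f^n(t)$ then converge as measures, and their uniform integrability and bounds show that the limit lies in $L^1\cap L^p$, uniformly in $t$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{T:Main}}]
Proposition~\ref{P:Candidate} provides a limit with the stated bounds and verifies the hypotheses of Theorem~\ref{T:Stability}. By that theorem, the limit is a weak solution of $(E_0)$ on every interval $[0,T]$.
\end{proof}

\begin{remark}
The defect term of \cite{Poupaud} is the difference between the distributional limit of $Q(u^n,\phi)$ and $Q(u,\phi)$. Theorem~\ref{T:Stability} says that this difference is zero for every test function, for every sequence that satisfies its hypotheses.
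\end{remark}

\begin{remark}
We make no claim of uniqueness, and in Corollary~\ref{C:Finite}(c) we do not exclude that the vortices meet. When $u_0$ has uniformly locally finite energy but does not decay, Theorem~\ref{T:Main} gives a solution in the sense of Definition~\ref{D:Weak}, but we have not shown that its energy remains locally finite. The sign condition is used in two estimates, \eqref{e:Mass} and \eqref{e:IY}, and our argument does not cover measures whose singular part changes sign.
\end{remark}

\end{document}
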